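# Contact homology lifts to an invariant over ℤ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the contact homology algebra of every closed contact manifold has an invariant integral lift. Specifically, we construct a differential on the free $E_\infty$-algebra generated by the group homology chains of the isotropy groups of the Reeb orbits. Its homology is functorial under exact cobordisms and becomes Pardon's contact homology after tensoring with $\mathbb Q$. We assume nothing about dimension, contractible orbits or transversality.

**Contents.** 1. Introduction. 2. Background on contact homology. 3. Virtual chains over the integers. 4. The integral contact algebra and its invariance. 5. Cylindrical theory and computations.

## 1. Introduction

Contact homology was introduced by Eliashberg [Eli98] and Eliashberg–Givental–Hofer [EGH00]. Let $(Y^{2n-1},\xi)$ be a closed cooriented contact manifold with a nondegenerate contact form $\lambda$. The good Reeb orbits freely generate a supercommutative algebra, and rigid genus zero curves in $\mathbb R\times Y$ with one positive puncture give it a differential. Pardon [Par19] and Bao–Honda [BH23] made this rigorous and proved that the homology is an invariant of $\xi$. Both constructions work over $\mathbb Q$.

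The denominators in the definition are orders of finite groups. An orbit $\gamma$ of multiplicity $d_\gamma$ has isotropy group $G_\gamma=\mathbb Z/d_\gamma$. This group acts on the orientation line $\mathfrak o_\gamma$, nontrivially exactly when $\gamma$ is bad. A finite list $\Gamma$ of orbits, in which $\gamma$ appears $n_\gamma$ times, has symmetry group $G_\Gamma=\prod_\gamma G_\gamma\wr\mathfrak S_{n_\gamma}$, which acts on $\mathfrak o_\Gamma=\bigotimes_{\gamma\in\Gamma}\mathfrak o_\gamma$. The classical complex is the sum of the coinvariants $(\mathfrak o_\Gamma\otimes\mathbb Q)_{G_\Gamma}$ over lists up to reordering.

### 1.1. Context

The problem of lifting contact homology to $\mathbb Z$ is recorded in [Par19, §1], and Chanda [Cha26] describes it as unresolved. He proves that the obvious approach fails even in the simplest setting. For hypertight forms, that is, forms without contractible orbits, the cylindrical differential has integer coefficients. Its integral homology nevertheless depends on the form.

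The closest positive results are the following. Hutchings–Nelson [HN22] construct an invariant integral lift of the *cylindrical* theory for *hypertight* forms. Chanda–Hirschi [CH25] associate a flow category to any nondegenerate form, and leave its invariance and its multiplicative structure to future work.

The expectation that one should pass from coinvariants to homotopy coinvariants is not new. See [Par19, §1], the closing remark of [Cha26], and Abouzaid's proposal, reported in [CH25], to treat Reeb orbits as orbifolds. Borel-equivariant virtual chains appear in [AB21, Abo22], and norm maps play a central role in [AB21]. The integral Hamiltonian Floer theories of [BX22, Rez22] use a different method, namely special perturbations.

### 1.2. Main Results

In this article we construct the lift of the full algebra for all closed contact manifolds. To encode the $\mathbb Z/2$-grading we work over $\Lambda=\mathbb Z[u^{\pm1}]$, where $|u|=2$.

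**Theorem A** (Theorem 4.4). *After auxiliary choices, $(Y,\lambda)$ determines an $E_\infty$-algebra $CC(Y,\lambda)$, free as a $\Lambda$-module, with the following properties.*

1. *It is filtered by action and word length, and its associated graded complex is the sum of group homology complexes*
$$\bigoplus_{[\Gamma]}C_*(G_\Gamma;\mathfrak o_\Gamma)\otimes\Lambda .$$
2. *Up to quasi-isomorphism of $E_\infty$-algebras it depends only on $(Y,\xi)$.*
3. *An exact cobordism induces a map of $E_\infty$-algebras from its positive end to its negative end. Up to chain homotopy, these maps depend only on the deformation class of the cobordism and respect identities and composition.*

Thus for every commutative ring $\Bbbk$, the homology $CH(Y,\xi;\Bbbk)=H(CC(Y,\lambda)\otimes\Bbbk)$ is a functor from the exact cobordism category to supercommutative rings.

**Theorem B** (Theorem 4.5). *The functor $CH(-;\mathbb Z)\otimes\mathbb Q$ is naturally isomorphic to the contact homology functor of [Par19].*

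There is also a cylindrical version. It explains the discrepancy found in [Cha26].

**Theorem C** (Theorem 5.1). *For the Brieskorn manifold $\Sigma(2,4,5)$, the integral cylindrical theory in the class of the regular fiber is, up to a shift,*
$$\mathbb Z,\ \ \mathbb Z/5,\ \ \mathbb Z\ \text{ in degrees }0,1,2,\qquad \mathbb Z/2\oplus(\mathbb Z/5)^2\ \text{ in odd degrees}\ge3,$$
*and zero otherwise. This holds for every nondegenerate hypertight form defining the standard contact structure.*

### 1.3. AI Disclosure

This article was written by an AI system.

## 2. Background on contact homology

All the analysis we need is in [Par19], and the virtual chain complexes come from [Par16]. We restate these results in a form suited to integer coefficients. The Koszul sign rule is in force throughout.

### 2.1. Blocks and types

Fix a base point on each simple orbit. A *marker* at a puncture is a tangent ray asymptotic to the base point. The markers at a puncture asymptotic to $\gamma$ form a $G_\gamma$-torsor. Choose an integer $|\gamma|$ with the parity of $\mathrm{CZ}(\gamma)+n-3$, place $\mathfrak o_\gamma$ in that degree, and put $|\Gamma|=\sum_{\gamma\in\Gamma}|\gamma|$.

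Lists of orbits, good or bad, form a groupoid. A morphism is an orbit-preserving bijection together with an element of $G_\gamma$ for each entry $\gamma$.

We treat differentials, cobordism maps and homotopies together, using the exact case of [Par19, Setup IV]. This consists of:

- manifolds $Y^0,Y^1,Y^2$ with nondegenerate contact forms;
- exact cobordisms $W^{01}$ and $W^{12}$, where $W^{ij}$ has positive end $Y^i$ and negative end $Y^j$;
- a family of exact cobordisms $W^{02}_t$, $t\in[0,\infty]$, which breaks into $W^{01}$ and $W^{12}$ at $t=\infty$.

All of these carry admissible almost complex structures. Curves come in the following *kinds* $\kappa$.

| kind $\kappa$ | target | weight $\lvert\kappa\rvert$ |
|---|---|---|
| $ii$ | $\mathbb R\times Y^i$, modulo translation | $-1$ |
| $01,\ 12,\ 02$ | $W^{01},\ W^{12},\ W^{02}_0$ | $0$ |
| $012$ | $W^{02}_\infty$ | $0$ |
| $\mathsf h$ | $W^{02}_t$, with $t$ varying | $1$ |

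Kinds compose. The kinds $ii$ act as identities, and $01$ followed by $12$ is $012$.

A *block* $c$ of kind $\kappa\ne012,\mathsf h$ is a vertex with one input orbit and a list of output orbits. A block of kind $\mathsf h$ consists of a possibly empty list of inputs, a list of outputs, and a map from outputs to inputs. It has one vertex for each input.

Let $\overline{\mathcal M}(c)$ be Pardon's compactified moduli space of genus zero curves with these ends. We include all homotopy classes and put a marker at every puncture. In kind $ii$ trivial cylinders are excluded, and in kind $\mathsf h$ all components share one value of $t$. We keep only the blocks with $\overline{\mathcal M}(c)\neq\emptyset$.

A *type* $T$ of kind $\kappa$ is a forest assembled from blocks, with a list $\Gamma^+$ of inputs at the positive end of $\kappa$ and a list $\Gamma^-$ of outputs at its negative end. Each edge carries an orbit $\gamma$ and a *twist* in $G_\gamma$. Apart from symplectization blocks, $T$ contains blocks of kind $\kappa$, or of kinds $01$ and $12$ if $\kappa=012$. If $\kappa=\mathsf h$, there is exactly one block of kind $\mathsf h$. In kind $ii$ we allow bare edges, so the types without blocks are the morphisms of lists.

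We identify two types if there is an isomorphism between them preserving all labels and orderings. Such an isomorphism is unique. Grafting of types, with twists multiplied along joined edges, is therefore strictly associative. So is disjoint union of types of the same kind $\kappa\ne\mathsf h$.

A *morphism* $T\to T'$ is a way of obtaining $T$ by substituting a type $T_c$ for each block $c$ of $T'$, again multiplying twists. Here $T_c$ is not a bare edge, and it has the same ends, map from outputs to inputs, and kind as $c$. If $c$ has kind $\mathsf h$, then $T_c$ may also have kind $02$ or $012$.

Morphisms are epimorphisms. The weight $|T|=\sum_{c\in T}|c|$ strictly increases along non-isomorphisms. Note that $\operatorname{Aut}T$ contains a copy of $G_\gamma$ for each interior edge.

### 2.2. Moduli spaces and implicit atlases

Put $\overline{\mathcal M}(T)=\prod_{c\in T}\overline{\mathcal M}(c)$. A morphism $T\to T'$ induces a map $\overline{\mathcal M}(T)\to\overline{\mathcal M}(T')$. It rotates markers by the twists of the $T_c$ and matches them along contracted edges. The following observation is also used in the closing remark of [Cha26].

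**Lemma 2.1.** *A holomorphic building has no nodes, and it has no nontrivial automorphism fixing its positive markers. In particular, $G_{\Gamma^-}$ acts freely on buildings with negative end $\Gamma^-$.*

*Proof.* By exactness, a component without a positive puncture is constant. In genus zero, stability then rules out nodes.

An automorphism has finite order. On a top component it has the form $z\mapsto az+b$ with $a>0$, so it is the identity there. Through the matchings it then fixes a ray at the positive puncture of each component immediately below, and we continue downwards. ∎

Recall the data of an implicit atlas $A$ on a space $X$. Each $\alpha\in A$ has a finite *covering group* $\Pi_\alpha$ and a representation $E_\alpha$. Each finite $I\subset A$ has a $\Pi_I$-space $X_I$ with a map $s_I:X_I\to E_I$, and $X_\emptyset=X$. For $I\subset J$, the quotient $s_{J\setminus I}^{-1}(0)/\Pi_{J\setminus I}$ is identified with an open set $U_{IJ}\subset X_I$.

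The axioms [Par16, §3] are of three sorts. There are compatibilities, such as $U_{IJ}\cap U_{IJ'}=U_{I,J\cup J'}$. There are local conditions on the regular loci $X_I^{\rm reg}$, which are manifolds. Finally, the regular loci must cover $X$.

In Pardon's atlas $A^{\rm Par}(T)$, an index $\alpha$ consists of a connected subtree $S\subset T$, an integer $r$, a divisor, a space $E_\alpha$, and a linear family $\nu_\alpha$ of inhomogeneous terms parametrized by $E_\alpha$. A thickened building solves the perturbed equation. Its part over $S$ must meet the divisor transversally in exactly $r$ points, and an ordering of these points is part of the data. The covering group $\Pi_\alpha=\mathfrak S_r$ changes the ordering.

**Theorem 2.2** ([Par19, §§2, 3, 5]). *The following hold with $A=A^{\rm Par}$.*

**(M1)** *The spaces $\overline{\mathcal M}(T)$ are compact Hausdorff. Only finitely many types have a given positive end.*

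**(M2)** *$A(T)$ is an implicit atlas with boundary on $\overline{\mathcal M}(T)$. A morphism $T\to T'$ functorially induces a subatlas inclusion $A(T')\subset A(T)$, and maps of the thickened spaces indexed by $A(T')$. The atlas of a grafting or disjoint union contains the product atlas.*

**(M3)** *Let $x\in\overline{\mathcal M}(T)$ be a building of type $T_x\to T$. Let $\mathcal P_x$ be the poset of isomorphism classes $p$ of factorizations $T_x\to T'\to T$. A small neighborhood $N$ of a lift of $x$ to a regular thickened space is stratified by $\mathcal P_x$. Each closed stratum $N_{\le p}$ is a topological manifold of codimension $|T|-|T'|$ with boundary $N_{<p}$. For $T'\to T$, the preimage of $N$ in the thickened space of $T'$ is $\bigsqcup_fN_{\le[f]}$, where $f$ runs over the morphisms $T_x\to T'$ over $T$.*

**(M4)** *Once $\mathbb R$ and $[0,\infty]$ are oriented, the orientation sheaf of $\overline{\mathcal M}(c)$ is equivariantly identified with $\mathfrak o_{\Gamma^+}\otimes\mathfrak o_{\Gamma^-}^\vee$. On faces of codimension one, the boundary and product orientations differ by the usual signs of the master equations, displayed in (4.1) below.*

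Pardon records homotopy classes and divides $\overline{\mathcal M}(T)$ by the rotations at interior edges. We have taken the union over homotopy classes and pulled his atlases back along this quotient map. The last sentence of (M3) uses Lemma 2.1.

### 2.3. Virtual chains

Let $R$ be $\mathbb Z$ or $\mathbb Q$, and now write $\Lambda=R[u^{\pm1}]$. We abbreviate the singular chain complex $C_*(N,N\setminus K;R)$ to $C_*(N|K)$.

**Theorem 2.3** ([Par16, §§4, 6], [Par19, §4.1]). *Let $X$ carry a locally orientable implicit atlas with boundary $A$ of virtual dimension $d$. Suppose that every $|\Pi_\alpha|$ is invertible in $R$. For compact $K\subset X$ there are complexes $C(X|K;A)=C^{d-*}_{\rm vir}(K\operatorname{rel}\partial;A)$ with the following properties.*

**(V1)** *They are contravariant in $K$, vanish for $K=\emptyset$, and satisfy Mayer–Vietoris.*

**(V2)** *If $K$ lies in a chart $N\subset X_I^{\rm reg}/\Pi_I$ without isotropy, there is a natural quasi-isomorphism $C_{*+\dim E_I}(N|K)\to C(X|K;A)$.*

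**(V3)** *Enlarging the atlas induces quasi-isomorphisms, and maps as in (M2) induce pushforwards. There are strictly associative and commutative products for product atlases. These operations commute with each other. In charts they are the usual pushforward and Eilenberg–Zilber maps.*

**(V4)** *The cone of $C(\partial X|K\cap\partial X;A)\to C(X|K;A)$ has homology $\check H^{d-*}(K;\mathfrak o_X)$. In charts, this identification is Poincaré–Lefschetz duality.*

**(V5)** *The stabilized chains of $(E_A,E_A\setminus0)$ form a complex $E(A)$ with homology $R$ in degree zero. These complexes also have enlargement and product maps. There is a map $s:C(X|X;A)\to E(A)$ compatible with (V3). It sends a regular point of virtual dimension zero to the class $1$.*

The virtual dimension of $\overline{\mathcal M}(T)$ is locally constant and has the parity of
$$d(T)=|\Gamma^+|-|\Gamma^-|+|T|.$$
On the part where it equals $d(T)+2k$, we lower the degrees of virtual chains by $2k$ and multiply $s$ by $u^{-k}$. This gives a complex $C(T;A)$ and a map $s:C(T;A)\to E(A)\otimes\Lambda$.

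## 3. Virtual chains over the integers

Our strategy is as follows.

- Use the positive marker to order the intersections with each divisor. This removes the covering groups, so Theorem 2.3 applies over $\mathbb Z$.
- Assemble the virtual chains into complexes $V$ on which grafting, disjoint union and counting are strictly compatible.
- Solve the master equations in $V$, with the orientation lines replaced by free resolutions. Since $G_{\Gamma^-}$ acts freely, each obstruction lies in a torsion-free group and can be computed rationally.

This section carries out the first two steps.

### 3.1. Removing the covering groups

**Proposition 3.1.** *There are atlases $A^{\rm ord}(T)$ with trivial covering groups such that Theorem 2.2 holds for $A^{\rm ord}$ and for $A^{\rm ord}\sqcup A^{\rm Par}$.*

*Proof.* Let $\alpha\in A^{\rm Par}(T)$ have subtree $S$. Consider a thickened building with no nodes over $S$.

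The marker at the top of $S$ identifies the top component, minus its positive puncture, with $\mathbb C$. We require the marker to point along the positive real axis, so the identification is unique up to translation and positive dilation. At each negative puncture, the matching carries the positive real direction to a ray at the positive puncture of the next component. Continuing downwards, we identify every component with $\mathbb C$ in the same sense.

Two of the $r$ intersection points, $a\ne b$, determine distinct points $z_a,z_b$ in the lowest component that lies at or above both. Put
$$\theta_{ab}=\frac{z_b-z_a}{|z_b-z_a|}.$$
These are the angle functions on the real oriented compactification of the configuration space of $\mathbb C$; see [KSV95].

They are continuous in the Gromov topology. Indeed, the intersection points vary continuously because they are transverse. Moreover, a curve near a broken one arises by inserting the lower component at a puncture $z_0$ through $z=z_0+\delta z'$. Convergence to the broken curve with its matching implies $\delta\to0$ and $\arg\delta\to0$.

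Let $A^{\rm ord}(T)$ consist of the pairs $(\alpha,w)$ with $\nu_\alpha\ne0$ and $w\in S^1$. Such an index has trivial covering group. It thickens in the same way as $\alpha$, with two further conditions: there are no nodes over $S$, and
$$\operatorname{Re}(\bar w\,\theta_{ab})>0\qquad\text{for all }a<b.\tag{3.1}$$
These conditions are open, are unaffected by the other covering groups, and hold for at most one ordering.

If no $\theta_{ab}$ is perpendicular to $w$, then (3.1) holds for exactly one ordering. To find it, sort the points by the value of $\operatorname{Re}(\bar wz)$ at their projections to the top component, and sort points with the same projection recursively.

We check the axioms. Each axiom other than covering involves only finitely many indices. If one $\alpha$ underlies several of them, we may rescale $\nu_\alpha$ in each copy, which gives distinct elements of $A^{\rm Par}$ with isomorphic thickenings. So the new thickened spaces are open subsets of old ones, and the local axioms, (M3) and (M4) are inherited.

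Our conditions select an open set on which the quotient map by $\mathfrak S_r$ is injective. Hence the new footprint maps, modulo the remaining covering groups, are open embeddings. The new $U_{IJ}$ is cut out of the old one by one condition for each new index in $J\setminus I$, namely that an admissible ordering exists. The compatibility axioms follow.

For the covering axiom, take a holomorphic building and a regular thickening of it in Pardon's atlas, omitting indices with $\nu_\alpha=0$. There are no nodes by Lemma 2.1. Choose each $w$ generically and reorder the points.

Finally, a morphism of types rotates the top marker of a subtree by a fixed root of unity, and we rotate $w$ accordingly. Condition (3.1) involves only the part of the building over $S$, so it is compatible with products. This gives (M2). ∎

From now on, either $R=\mathbb Z$ and $A=A^{\rm ord}$, or $R=\mathbb Q$ and $A$ is any of the three systems of atlases.

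### 3.2. A strict count

We need a count with values in $\Lambda$ rather than $E(A)\otimes\Lambda$. As a commutative substitute for cochains on an interval we use cochains on a cube, in the spirit of [RS20].

**Lemma 3.2.** *There are complexes $\widetilde C(T;A)$ carrying the operations of (V3), a quasi-isomorphism $\widetilde C(T;A)\to C(T;A)$, and a chain map $\epsilon:\widetilde C(T;A)\to\Lambda$. Both maps respect the operations, and $\epsilon$ agrees with $s$ on homology.*

*Proof.* Let $\Omega(A)$ be the colimit, over finite $I\subset A$, of the cellular cochains of $[0,1]^I$. Then $\Omega(A)\otimes\Omega(B)=\Omega(A\sqcup B)$. The evaluations $\mathrm{ev}_0$ and $\mathrm{ev}_1$ at $(0,\dots,0)$ and $(1,\dots,1)$ are multiplicative homotopy equivalences $\Omega(A)\to R$. They are jointly surjective if $A\ne\emptyset$.

Let $\tau_{\ge0}E(A)$ be the subcomplex of degree zero cycles and chains of positive degree. Put
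$$\widetilde E(A)=\{x\in E(A)\otimes\Omega(A):\mathrm{ev}_1x\in\tau_{\ge0}E(A)\},\qquad\epsilon(x)=[\mathrm{ev}_1x]\in H_0E(A)=R.$$
The inclusion $\tau_{\ge0}E(A)\subset E(A)$ is a quasi-isomorphism. Hence $\mathrm{ev}_0:\widetilde E(A)\to E(A)$ is a surjective quasi-isomorphism. For $A=\emptyset$ it is the identity.

Define $\widetilde C(T;A)$ as the fiber product of $C(T;A)$ and $\widetilde E(A)\otimes\Lambda$ over $E(A)\otimes\Lambda$. Each step respects enlargements, pushforwards and products. ∎

### 3.3. The complexes $V$

Let $V_\kappa(\Gamma^+,\Gamma^-)$ be the normalized total complex of the simplicial object
$$[p]\longmapsto\bigoplus_{T_0\to\cdots\to T_p}\widetilde C\big(T_0;A(T_p)\big).\tag{3.2}$$
The sum runs over strings of types of kind $\kappa$ with the given ends. For $\kappa=\mathsf h$ we also admit types of kinds $02$ and $012$. The first face map is a pushforward, and the last is an enlargement of the atlas. This is Pardon's homotopy colimit [Par19, §4], except that we do not identify isomorphic strings.

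Using the shuffle product, grafting and disjoint union give strictly associative operations on the complexes $V$. Disjoint union is symmetric and commutes with grafting. Grafting with bare edges gives actions of $G_{\Gamma^\pm}$, and by associativity grafting is balanced over these groups. Extending $\epsilon$ by zero for $p>0$ gives a chain map $\epsilon:V\to\Lambda$ that is multiplicative for both operations.

We filter $V$ by the weight of $T_p$. Both operations pass to the associated graded $\operatorname{gr}V$.

A *slot* $\sigma=(\kappa,\Gamma^+,\Gamma^-)$ is the kind and the ends of some block. We use the following notation.

- $G^\pm=G_{\Gamma^\pm}$ and $d=|\Gamma^+|-|\Gamma^-|+|\kappa|$.
- $X_\sigma$ is the disjoint union of the spaces $\overline{\mathcal M}(c)$ over the blocks $c$ in $\sigma$.
- $V_\sigma\subset V_\kappa(\Gamma^+,\Gamma^-)$ is the summand formed by the types mapping to these blocks. Only bare edges are omitted. Each such type $T$ has a unique morphism to a block, and its *codimension* is $|\kappa|-|T|$.
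- $F^q\subset V_\sigma$ is spanned by the strings in which $T_p$ has codimension at least $q$.

**Proposition 3.3.** *Let $(M,e)$ be $(V_\sigma/F^1,d)$ or $(F^1,d-1)$.*

**(a)** *We have $H_j(M)=0$ for $j>e$. Moreover, $H_d(V_\sigma/F^1)$ is the group of sections of the orientation sheaf of $X_\sigma$.*

*By (M4), each block therefore has a fundamental class $[c]:\mathfrak o_{\Gamma^+}\to H_d(V_\sigma/F^1)\otimes\mathfrak o_{\Gamma^-}$, and $[X_\sigma]=\sum_c[c]$ is invariant under $G^+\times G^-$. For a type $T$, let $[T]$ be the product in $H(\operatorname{gr}V)$ of the classes of its blocks.*

**(b)** *The norm map $(M\otimes\mathfrak o_{\Gamma^-})_{hG^-}\to(M\otimes\mathfrak o_{\Gamma^-})^{hG^-}$ from homotopy coinvariants to homotopy invariants is a quasi-isomorphism.*

**(c)** *The map $H_{d-1}(F^1)\to H_{d-1}(F^1/F^2)\otimes\mathbb Q$ is injective. It sends the boundary $\partial[X_\sigma]$ to*
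$$\sum_T\pm\frac{[T]}{|\operatorname{Aut}T|},\tag{3.3}$$
*where $T$ runs over isomorphism classes of codimension one types, with the signs of (M4).*

*Proof.* **Localization.** For any type $T$, let $B(T)$ be the complex (3.2) for the category of types over $T$, filtered by codimension relative to $T$. Then $V_\sigma=\bigoplus_cB(c)$.

Up to filtered quasi-isomorphism we may replace $\widetilde C$ by $C$, and every atlas $A(T_p)$ by $A(T)$. For compact $K\subset\overline{\mathcal M}(T)$, define $B(T|K)$ by localizing each term at the preimage of $K$. By (V1), these complexes and the subquotients of their filtrations satisfy Mayer–Vietoris.

Call $K$ *small* if it lies in a chart $N$ as in (M3). We suppress the degree shift by $\dim E_I$. By (V2) and the last sentence of (M3), $B(T|K)$ is then filtered quasi-isomorphic to the bar complex of the functor $p\mapsto C_*(N_{\le p}|K)$ on the category of factorizations of $T_x\to T$. Since morphisms are epimorphisms, this category is equivalent to $\mathcal P_x$.

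For a downward closed subset $\mathcal Q\subset\mathcal P_x$, the bar complex over $\mathcal Q$ maps quasi-isomorphically to $C_*(\bigcup_{p\in\mathcal Q}N_{\le p}|K)$. This is clear if $\mathcal Q$ has a largest element. Otherwise choose a maximal $p$, write $\mathcal Q=(\mathcal Q\setminus p)\cup\mathcal Q_{\le p}$, and use induction on $|\mathcal Q|$. Both sides satisfy Mayer–Vietoris for this decomposition. For singular chains this holds because $N_{<p}$ has a collar in $N_{\le p}$, also after removing $K$.

For small $K$ we conclude that
$$B/F^1\simeq C_*(N,\partial N|K),\qquad F^1\simeq C_*(\partial N|K),\qquad F^1/F^2\simeq\bigoplus_{\operatorname{codim}p=1}C_*(N_{\le p},N_{<p}|K).\tag{3.4}$$
In each case the homology vanishes above the dimension of the manifold. In that dimension it is the group of sections of the orientation sheaf over the part of $K$ in that manifold.

By Mayer–Vietoris and induction on the number of small sets in a cover, the vanishing holds for all compact $K$. The same induction shows that a class of top degree is determined by its restrictions to a finite cover by small sets.

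**Proof of (a).** It remains only to identify the top group. Pushforward maps $B(T|K)$ and its subcomplex $F^1$ to the virtual chains of $\overline{\mathcal M}(T)$ and of its boundary. These maps are quasi-isomorphisms for small $K$, hence for all $K$. Now apply (V4). Note that this argument applies to $B(T)/F^1$ for every $T$.

**Proof of (b).** The cone of the norm map is the Tate complex. It is an exact functor of $M$ and is acyclic for induced complexes.

By Lemma 2.1, $X_\sigma$ is a finite union of sets $G^-K$, where $K$ is compact and has pairwise disjoint translates. On an invariant compact subset of one such set, the localization of $M$ is quasi-isomorphic to an induced complex, by (V1). Mayer–Vietoris and induction on the number of sets give (b).

**Proof of (c).** Both assertions can be checked on small sets. In (3.4), the map in question restricts a section over $\partial N$ to the closed faces of codimension one. These faces cover $\partial N$, and the groups are torsion-free. So the map is injective. It sends $\partial[X_\sigma]$ to the boundary orientation of each face.

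Let $T$ have codimension one. The class $[T]$ is the image of $\bigotimes_{c\in T}[c]$ under
$$\bigotimes_{c\in T}B(c)/F^1\longrightarrow B(T)/F^1\longrightarrow F^1V_\sigma/F^2V_\sigma .$$
Computing in a product chart, the first map gives the product orientation of $\overline{\mathcal M}(T)$.

We compute the second map in a chart $N$ of $X_\sigma$. The preimage of $N$ has one sheet for each morphism $T_x\to T$. The group $\operatorname{Aut}T$ acts freely on these morphisms, and its orbits are the faces of $N$ of type $T$. Hence $[T]$ is $|\operatorname{Aut}T|$ times the product orientation on each such face, and zero on the other faces. Together with (M4), this gives (3.3). ∎

## 4. The integral contact algebra and its invariance

### 4.1. The algebra

Let $\mathcal O$ be the Barratt–Eccles operad $\mathcal E$ [BF04]. We need only that $\mathcal E(k)$ is a free resolution of $R$ over $\mathfrak S_k$, with $\mathcal E(0)=\mathcal E(1)=R$. Let $P_\gamma$ be the periodic free resolution of $\mathfrak o_\gamma\otimes R$ over $G_\gamma$. For simple $\gamma$, take $P_\gamma=\mathfrak o_\gamma\otimes R$. We call these the *standard* choices.

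For $R=\mathbb Q$ we also allow the *commutative* choices $\mathcal O=\mathrm{Com}$ and $P_\gamma=\mathfrak o_\gamma\otimes\mathbb Q$. A cobordism may have a standard positive end and a commutative negative end, but not the reverse.

For $\Gamma=(\gamma_1,\dots,\gamma_k)$ put
$$P(\Gamma)=\mathcal O(k)\otimes P_{\gamma_1}\otimes\cdots\otimes P_{\gamma_k},\qquad CC=\Lambda\otimes\bigoplus_{[\Gamma]}P(\Gamma)_{G_\Gamma}.$$
Then $P(\Gamma)$ is a projective resolution of $\mathfrak o_\Gamma\otimes R$ over $G_\Gamma$. The complex $CC$ is the free $\mathcal O$-algebra over $\Lambda$ on $\bigoplus_\gamma(P_\gamma)_{G_\gamma}$. We will deform its differential.

Consider functors $M$ from the groupoid of lists to complexes. Call $M$ an *algebra* if it has equivariant operations
$$\mathcal O(k)\otimes M(\Gamma_1)\otimes\cdots\otimes M(\Gamma_k)\to M(\Gamma_1\cdots\Gamma_k)$$
satisfying the usual axioms. Thus $P$ is the free algebra on the $P_\gamma$. Put
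$$(V_\kappa\otimes P)(\Gamma^+)=\bigoplus_{[\Gamma^-]}V_\kappa(\Gamma^+,\Gamma^-)\otimes_{G_{\Gamma^-}}P(\Gamma^-),\qquad L_\kappa=\operatorname{Hom}(P,V_\kappa\otimes P).$$
The sum is finite by (M1), and $L_\kappa$ is the complex of natural transformations. For $\kappa\ne\mathsf h$, disjoint union makes $V_\kappa\otimes P$ an algebra. We regard $L_{02}$ and $L_{012}$ as subcomplexes of $L_{\mathsf h}$.

For $f\in L_\kappa$ and $g\in L_{\kappa'}$, let $gf$ be the composite
$$P\xrightarrow{f}V_\kappa\otimes P\xrightarrow{1\otimes g}V_\kappa\otimes V_{\kappa'}\otimes P\xrightarrow{\rm graft}V_{\kappa\kappa'}\otimes P.$$
This product is associative and satisfies the Leibniz rule. Bare edges give its units.

Applying $\epsilon$ and taking coinvariants turns $f$ into a $\Lambda$-linear map $\epsilon(f)$ between the algebras $CC$ of the two ends. This assignment respects differentials, composition, homomorphisms and derivations.

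A *system* consists of:

- derivations $D_i\in L_{ii}$ of degree $-1$, along the unit, whose values on generators involve no bare edges;
- homomorphisms $\Phi_{ij}\in L_{ij}$ of degree $0$, for $i<j$;
- an element $\Psi\in L_{\mathsf h}$ of degree $1$.

For a slot $\sigma$ and a complex $M$ of $G^+\times G^-$-modules, write
$$\mathbb L(M)=\operatorname{Hom}_{G^+}\big(P(\Gamma^+),\,M\otimes_{G^-}P(\Gamma^-)\big).$$
The functor $\mathbb L$ is exact and preserves quasi-isomorphisms. Since $P$ is a free algebra, a system is the same thing as an arbitrary family of elements $m_\sigma\in\mathbb L(V_\sigma)$ of degree $|\kappa|$, one for each slot.

The *master equations* are
$$\begin{aligned}dD_i&=-D_iD_i,\\ d\Phi_{ij}&=\Phi_{ij}D_i-D_j\Phi_{ij},\\ d\Psi&=\Phi_{12}\Phi_{01}-\Phi_{02}-D_2\Psi-\Psi D_0.\end{aligned}\tag{4.1}$$
If they hold, then $d+\epsilon(D_i)$ is a differential on $CC$ compatible with the $\mathcal O$-algebra structure. The maps $\epsilon(\Phi_{ij})$ are then homomorphisms of differential algebras, and $\epsilon(\Psi)$ is a chain homotopy between $\epsilon(\Phi_{02})$ and $\epsilon(\Phi_{12})\epsilon(\Phi_{01})$.

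### 4.2. Solving the master equations

Let $f\in\mathbb L(M)$ be a cycle. Compose it with the transfer $M\otimes_{G^-}P(\Gamma^-)\to M\otimes\mathfrak o_{\Gamma^-}$, which augments and then sums over $G^-$. Passing to homology gives
$$\rho(f)\in\operatorname{Hom}\big(\mathfrak o_{\Gamma^+},H(M)\otimes\mathfrak o_{\Gamma^-}\big)^{G^+\times G^-}.$$
The map $\rho$ is natural in $M$ and commutes with connecting homomorphisms.

**Lemma 4.1.** *For $(M,e)$ as in Proposition 3.3, $\rho$ is an isomorphism*
$$H_{e-|\Gamma^+|+|\Gamma^-|}\,\mathbb L(M)\cong\operatorname{Hom}\big(\mathfrak o_{\Gamma^+},H_e(M)\otimes\mathfrak o_{\Gamma^-}\big)^{G^+\times G^-}.$$

*Proof.* Suppose a complex with a group action has no homology above some degree. Then neither do its homotopy invariants, and in that degree their homology is the invariant part of the original homology.

The transfer is the norm map followed by the forgetful map from homotopy invariants. By Proposition 3.3(a) and (b), the complex $M\otimes_{G^-}P(\Gamma^-)$ therefore has no homology above degree $e+|\Gamma^-|$. In that degree, the transfer identifies its homology with $(H_e(M)\otimes\mathfrak o_{\Gamma^-})^{G^-}$.

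The functor $\operatorname{Hom}_{G^+}(P(\Gamma^+),-)$ computes homotopy invariants twisted by $\mathfrak o_{\Gamma^+}^\vee$. Applying the first paragraph once more finishes the proof. ∎

The right sides of (4.1) have components in $\mathbb L(F^1)$. So for a solution, each $m_\sigma$ is a cycle modulo $F^1$. We call a solution *fundamental* if $\rho(m_\sigma\bmod F^1)=[X_\sigma]$ for every slot.

**Theorem 4.2.** *Fundamental solutions exist. One may choose each $D_i$ separately, then each $\Phi_{ij}$ separately, and any such choices can be completed by some $\Psi$.*

*Proof.* Let $\ell(\sigma)$ be the largest codimension of a type in $\sigma$. It is finite by (M1). Suppose that a block in $\sigma'$ belongs to a type of positive codimension in $\sigma$. Replacing that block by a type of maximal codimension shows that $\ell(\sigma')<\ell(\sigma)$.

We treat the kinds in the stated order and use induction on $\ell$ within each kind. The $\sigma$-component of (4.1) reads
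$$dm_\sigma=b_\sigma,$$
where $b_\sigma\in\mathbb L(F^1)$ involves only elements already chosen.

**Step 1: $b_\sigma$ is a cycle.** For any system, let $Z_i$, $Z_{ij}$ and $Z_{\mathsf h}$ be the left sides of (4.1) minus the right sides. Because grafting commutes with disjoint union and $D_i$ is odd, $Z_i$ is a derivation and $Z_{ij}$ is a derivation along $\Phi_{ij}$. They are therefore determined by their components in slots. The Leibniz rule gives
$$\begin{aligned}dZ_i&=Z_iD_i-D_iZ_i,\\ dZ_{ij}&=Z_j\Phi_{ij}-\Phi_{ij}Z_i-D_jZ_{ij}-Z_{ij}D_i,\\ dZ_{\mathsf h}&=Z_2\Psi-\Psi Z_0-D_2Z_{\mathsf h}+Z_{\mathsf h}D_0-Z_{12}\Phi_{01}-\Phi_{12}Z_{01}+Z_{02}.\end{aligned}$$
Temporarily set all unchosen elements to zero. The $\sigma$-components of the right sides involve only errors in earlier slots, and these vanish. The error in the slot $\sigma$ is $-b_\sigma$. Hence $db_\sigma=0$.

**Step 2: $\rho(b_\sigma)=\partial[X_\sigma]$.** By Proposition 3.3(c), it suffices to check this in $H(\operatorname{gr}V)\otimes\mathbb Q$. After tensoring with $\mathbb Q$ and passing to homology, $P(\Gamma)$ becomes $\mathfrak o_\Gamma\otimes\mathbb Q$ and $\mathcal O$ becomes the commutative operad.

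For a class $\mathcal C$ of types with a fixed positive end, put
$$\int_{\mathcal C}=\sum_{[\Gamma^-]}\frac1{|G_{\Gamma^-}|}\sum_T\frac{[T]}{|\operatorname{Aut}T|}\ :\ \mathfrak o_{\Gamma^+}\longrightarrow\bigoplus_{[\Gamma^-]}H(\operatorname{gr}V;\mathbb Q)\otimes_{G_{\Gamma^-}}\mathfrak o_{\Gamma^-}.$$
The inner sum runs over isomorphism classes in $\mathcal C$ with negative end $\Gamma^-$. Equivalently, form the groupoid of types in $\mathcal C$ whose isomorphisms may also relabel and twist the negative end. Then $\int_{\mathcal C}$ is the sum of $[T]$ over this groupoid, weighted by inverse orders of automorphism groups.

The transfer multiplies invariant elements by $|G_{\Gamma^-}|$. So the normalization of the earlier elements $m_{\sigma'}$ says that they induce the corresponding components of $\int$ over one-block types.

Such weighted sums are multiplicative. The groupoid of disjoint unions is the product of the groupoids of the factors. The groupoid of graftings is fibered over the groupoid of upper types, and its fiber is the groupoid of lower types with fixed positive end. Hence each term on the right of (4.1) induces $\int$ over the codimension one types of the corresponding shape.

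Every codimension one type has exactly one of these shapes:

- in kind $ii$, it has two blocks;
- in a cobordism kind, it has one symplectization block, either above or below the cobordism;
- in a slot of kind $\mathsf h$, it either has one symplectization block above or below the $\mathsf h$-block, or has kind $02$ or $012$ and no symplectization block.

The cut into upper and lower parts is unique. Applying the transfer, we find that $\rho(b_\sigma)$ maps to (3.3), as required.

**Step 3: construction of $m_\sigma$.** By Lemma 4.1, there is $m'\in\mathbb L(V_\sigma)$ which is a cycle modulo $F^1$ and satisfies $\rho(m'\bmod F^1)=[X_\sigma]$. Then $dm'$ is a cycle in $\mathbb L(F^1)$, and
$$\rho(dm')=\partial[X_\sigma]=\rho(b_\sigma).$$
By Lemma 4.1 again, $b_\sigma-dm'=dm''$ for some $m''\in\mathbb L(F^1)$. Put $m_\sigma=m'+m''$. ∎

### 4.3. Invariance

For $R=\mathbb Z$, the standard choices and a fundamental $D$, we define
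$$CC(Y,\lambda)=\big(CC,\ d+\epsilon(D)\big).$$

**Lemma 4.3.** *Let $\sigma=(\kappa,\gamma,\gamma')$. Suppose that $X_\sigma$ consists of regular unbroken cylinders of virtual dimension zero. Then $m_\sigma$ is a cycle, and on homology it induces*
$$\mathfrak o_\gamma\to R[X_\sigma]\otimes_{G_{\gamma'}}\mathfrak o_{\gamma'},\qquad o\mapsto\sum_{x\in X_\sigma/G_{\gamma'}}x\otimes x(o).$$
*Here $x:\mathfrak o_\gamma\cong\mathfrak o_{\gamma'}$ is the orientation of the cylinder $x$. In particular, on zeroth group homology $\epsilon(m_\sigma)$ is the classical count of cylinders with a positive marker.*

*Proof.* We have $F^1=0$, and $H(V_\sigma)=R[X_\sigma]$ by (V2). This module is free over $G_{\gamma'}$, so the transfer is injective on homology. The transfer of the displayed map is $[X_\sigma]$. The last assertion follows from (V5). ∎

**Theorem 4.4.** *The algebra $CC(Y,\lambda)$ and the maps $\epsilon(\Phi)$ have the properties listed in Theorem A. The corresponding statements hold for each of the rational variants.*

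*Proof.* We follow the formal argument of [Par19, §1].

Order lists by total action, and order lists of equal action by decreasing length. This defines an exhaustive, well-ordered filtration of $CC$. A building in a symplectization either lowers action or consists of branched covers of trivial cylinders. A nontrivial branched cover increases length. So $\epsilon(D)$ strictly lowers the filtration, which proves (1).

Next take the trivial cobordism $\mathbb R\times Y$ with an $\mathbb R$-invariant almost complex structure. We allow different $D$ at its two ends, and also a standard positive end with a commutative negative end. We claim that $\epsilon(\Phi)$ is a quasi-isomorphism.

It preserves the filtration. On the associated graded, it is the map of free algebras induced by the slots $\sigma=(01,\gamma,\gamma)$. For such a slot, $X_\sigma$ consists of marked trivial cylinders. These are regular, and each of $G^+$ and $G^-$ acts simply transitively on them. By Lemma 4.3,
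$$m_\sigma:P_\gamma\to V_\sigma\otimes_{G^-}P'_\gamma$$
is a quasi-isomorphism, where $P'_\gamma$ is the resolution at the negative end.

The homology of $(V_\sigma)_{hG^+}$ is $R$, generated by a point. So $\epsilon:\Lambda\otimes(V_\sigma)_{hG^+}\to\Lambda$ is a quasi-isomorphism. Taking homotopy $G^+$-coinvariants of $m_\sigma$, we see that
$$\epsilon(m_\sigma):\Lambda\otimes(P_\gamma)_{G_\gamma}\to\Lambda\otimes(P'_\gamma)_{G_\gamma}$$
is a quasi-isomorphism.

Since $\Lambda$ is a graded principal ideal domain, a quasi-isomorphism of free differential $\Lambda$-modules is a homotopy equivalence. So the tensor powers of $\epsilon(m_\sigma)$ are quasi-isomorphisms, and they remain so after applying $\mathcal E(k)\otimes_{\mathfrak S_k}-$. Over $\mathbb Q$, the map $\mathcal E\to\mathrm{Com}$ also induces a quasi-isomorphism of free algebras. This proves the claim.

Now suppose that $W^{02}$ is deformation equivalent to the gluing of $W^{01}$ and $W^{12}$. By Theorem 4.2, any fundamental choices satisfy
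$$\epsilon(\Phi_{02})\simeq\epsilon(\Phi_{12})\,\epsilon(\Phi_{01}).\tag{4.2}$$
Take $W^{12}$ trivial. Then any two maps associated with deformations of $W^{01}$ are homotopic to the same composite, and hence to each other.

For a trivial cobordism with identical data at both ends, the map is a homotopy equivalence by the claim. By (4.2) it is idempotent up to homotopy, so it is homotopic to the identity. This proves (3).

Finally, two choices of data for $(Y,\xi)$ are joined in both directions by the symplectization of $\xi$. By (3), the resulting algebra maps are mutually inverse on homology. This proves (2). ∎

### 4.4. Comparison with rational contact homology

**Theorem 4.5.** *The functor $CH(-;\mathbb Z)\otimes\mathbb Q$ is naturally isomorphic, as a ring-valued functor, to the contact homology of [Par19].*

*Proof.* Suppose a map between two families of complexes $V$ respects grafting, disjoint union, $\epsilon$, the filtrations and the classes $[c]$. It then carries a fundamental solution to a fundamental solution with the same image under $\epsilon$. By Theorem 4.4, it identifies the two functors.

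**Changing the atlas.** Apply this to extension of scalars from $\mathbb Z$ to $\mathbb Q$, and then to the inclusions
$$A^{\rm ord}\subset A^{\rm ord}\sqcup A^{\rm Par}\supset A^{\rm Par}.$$
We may therefore use $A^{\rm Par}$.

**Changing the resolutions.** The trivial cobordism from standard to commutative choices induces a ring isomorphism, by the claim in the previous proof. It is natural: by (4.2), both composites in the naturality square for a cobordism $W$ are homotopic to the map of $W$ with a standard positive end and a commutative negative end. We may therefore use the commutative choices.

**Identifying isomorphic strings.** Define $\overline V$ by replacing the direct sum in (3.2) with the colimit over the groupoid of strings. Over $\mathbb Q$ this colimit is exact. The proof of Proposition 3.3 applies to $\overline V$, with the poset $\mathcal P_x$ itself in place of the equivalent category of factorizations. Hence so do Theorems 4.2 and 4.4. Using the quotient map $V\to\overline V$, we may work with $\overline V$.

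**Recovering Pardon's counts.** The colimit divides $\overline{\mathcal M}(T_0)$ by the rotations at interior edges, which recovers Pardon's moduli space. With $C$ or $E$ in place of $\widetilde C$, and with homotopy classes recorded, this quotient construction gives his $\mathcal S$-modules $C_{\rm vir}$ and $C(E)$.

His counts are defined in [Par19, §4] as $p\circ\tilde w$, for any choice of the following maps of $\mathcal S$-modules:

- a map $w:\mathbb Q[\mathcal S]\to C_{\rm vir}$ representing the fundamental classes;
- a lift $\tilde w$ of $s\circ w$ to a cofibrant replacement $q:C^{\rm cof}(E)\to C(E)$;
- a map $p:C^{\rm cof}(E)\to\mathbb Q$ inducing the canonical isomorphism on homology.

The module built from $\widetilde E$ maps onto $C(E)$ by a quasi-isomorphism. By cofibrancy, $q$ lifts to a map $\tilde q$ into this module. We choose the lift first for contact manifolds and then extend it over cobordisms. Take $p=\epsilon\circ\tilde q$.

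Summing the pair $(w,\tilde q\tilde w)$ over homotopy classes gives invariant chains $w_\sigma:\mathfrak o_{\Gamma^+}\to\overline V_\sigma\otimes\mathfrak o_{\Gamma^-}$ representing $[X_\sigma]$. That $w$ and $\tilde w$ are maps out of $\mathbb Q[\mathcal S]$ means that
$$dw_\sigma=\sum_T\pm\frac{w_T}{|\operatorname{Aut}T|}.$$
Here $T$ runs over codimension one types up to isomorphism, and $w_T$ is the product of the chains of its blocks. Our $\operatorname{Aut}T$ includes the rotations at interior edges, which account for Pardon's inverse multiplicities.

The count in Step 2 of Theorem 4.2 now applies at the chain level. It shows that the elements $m_\sigma=w_\sigma/|G^-|$ define fundamental $D$ and $\Phi$. Their images under $\epsilon$ are Pardon's differential and cobordism maps. ∎

## 5. Cylindrical theory and computations

If $\det_{\mathbb C}\xi$ is trivialized, take $|\gamma|=\mathrm{CZ}(\gamma)+n-3$. No powers of $u$ then occur, and we obtain a $\mathbb Z$-graded invariant of $\xi$ with its trivialization.

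If the forms are hypertight, there are no planes in the symplectizations or in the trivial cobordisms between them. Cylinders then break only into cylinders. So §§4.1–4.3 apply using only lists of length one, with the algebra structure omitted. They give a differential on $\Lambda\otimes\bigoplus_\gamma(P_\gamma)_{G_\gamma}$. Its homology $CH^{\rm cyl}(Y,\xi;\mathbb Z)$ splits by free homotopy classes and is independent of the nondegenerate hypertight form.

### 5.1. Computations for $\Sigma(2,4,5)$

The manifold $\Sigma(2,4,5)$ is Seifert fibered over a sphere with cone points of orders $2,5,5$. Building on [HM22], Chanda [Cha26, §3.2] constructs two nondegenerate hypertight forms from Morse functions $f$ and $1-f$ on the base. He equips them with almost complex structures for which the spaces of cylinders of virtual dimension at most one are regular.

In the class of the regular fiber, the orbits correspond to the critical points. We grade them by Morse index. For $1-f$ there are one simple minimum, three simple saddles, and four maxima of multiplicities $1,2,5,5$. All are good. The only nonzero classical differential goes from the maxima to the saddles, with matrix
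$$\begin{pmatrix}1&-2&0&0\\0&2&-5&0\\0&0&5&-5\end{pmatrix}.\tag{5.1}$$
For $f$, the classical homology is $\mathbb Z,0,\mathbb Z$.

**Theorem 5.1.** *In the class of the regular fiber, $CH^{\rm cyl}(\Sigma(2,4,5);\mathbb Z)$ is as stated in Theorem C.*

*Proof.* We use $1-f$. By regularity, there are no cylinders between distinct orbits of the same degree. Our complex is $\mathbb Z$ in degree $0$ and $\mathbb Z^3$ in degree $1$. From degree $2$ onwards it is the sum of the shifted complexes $C_*(\mathbb Z/t)$ for $t=1,2,5,5$.

By Lemma 4.3, the differentials out of degrees $1$ and $2$ are the classical ones. The matrix (5.1) has rank three, and its maximal minors are $10,10,25,50$ up to sign. So its kernel is $\mathbb Z$ and its cokernel is $\mathbb Z/5$.

The remaining differentials are those of the periodic complexes. They alternate between $0$ and multiplication by $t$, beginning with $0$ out of degree $3$. This gives the stated groups. ∎

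These are the integral homology groups of the classifying space of the base orbifold.

We can now locate the torsion that the classical complex of $f$ misses. Filter our complex for $f$ by Morse index. The multiply covered minima contribute $\mathbb Z/2\oplus(\mathbb Z/5)^2$ in degree one, through the first homology of their isotropy groups. The only possible higher differential goes from the maximum to this group, and it comes from one-dimensional moduli spaces. By invariance, its cokernel is $\mathbb Z/5$.

### 5.2. Torsion in the full algebra

Let $Q$ be a closed oriented hyperbolic manifold of dimension $n\ge5$. The Reeb orbits of $ST^*Q$ are noncontractible and good. They lie in distinct free homotopy classes, and all have degree $n-3$. So there are no planes and no nontrivial cylinders.

The words of length at least two form a subcomplex concentrated in degrees at least $2n-6>n-2$, and $\epsilon(D)$ vanishes on the quotient. Hence
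$$CH_{n-2}(ST^*Q;\mathbb Z)=\bigoplus_\gamma\mathbb Z/d_\gamma .$$
This group has torsion of every order, while rational contact homology vanishes in the same degree.

**Remark 5.2** (Reflections on integrality). The groups at the two ends of a moduli space play different roles. At the positive end we take homotopy invariants, which create no homology above the top degree, so isotropy there is harmless. At the negative end we take homotopy coinvariants, and there the action is free. The proof uses the single positive puncture in this step and in Proposition 3.1, so it does not extend as written to rational symplectic field theory.

Our homotopies are chain homotopies, as in [Par19]; we do not claim that they are homotopies of $E_\infty$-maps. We expect $CH^{\rm cyl}$ to agree with the equivariant theory of [HN22], but we have not proved this.

Theorem A also gives a numerical invariant, the characteristic of the ring $CH(Y,\xi;\mathbb Z)$. For an exact cobordism, the characteristic of the negative end divides that of the positive end. By Theorem B, the characteristic is nonzero exactly when rational contact homology vanishes. We do not know whether values greater than one occur.
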